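\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Ses}{\operatorname{Ses}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\rk}{\operatorname{rk}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title[Polarised varieties in characteristic $p$]{Effective birationality and boundedness of polarised varieties in positive characteristic}
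\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E05, 14J32, 14J45, 14G17.}
\keywords{Effective birationality. Calabi--Yau varieties. Fano varieties. Positive characteristic.}

\begin{abstract}
We show that a nef and big integral Weil divisor on an $\epsilon$-lc Calabi--Yau variety of positive characteristic has a bounded multiple which defines a birational map. The same holds for the anticanonical divisor of an $\epsilon$-lc weak Fano variety. The bounds do not depend on the characteristic. These results are unconditional for threefolds, in every characteristic. In higher dimension they assume log resolution, but not the minimal model program. We deduce that polarised $\epsilon$-lc Calabi--Yau threefolds of bounded volume are bounded in characteristic $p>5$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless another ground field is specified, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$. Both $k$ and $p$ are allowed to vary. We write $\mathcal P_n$ for the set of primes for which log resolution holds in dimension $\le n$ (Definition \ref{defn:res}). For $n\le 3$ this is the set of all primes \cite{CP08,CP09}.

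In characteristic $0$, Birkar proved that $|-mK_X|$ is birational for a bounded $m$ when $X$ is an $\epsilon$-lc weak Fano variety \cite[Theorem 1.2]{Bir19}. He later extended this to every nef and big integral Weil divisor $N$ on an $\epsilon$-lc variety such that $N-K_X$ is pseudo-effective, and deduced the boundedness of polarised Calabi--Yau varieties \cite{Bir23}. No bound on the Cartier index of $N$ is assumed. Like the results on pairs of general type in \cite{HMX13,HMX14}, the proofs use vanishing theorems, adjunction on covering families of non-klt centres, and the minimal model program.

Much less is known in positive characteristic. For surfaces we refer to \cite{Ale94,HK19,Das20}, and for pluricanonical maps of threefolds to \cite{Zha20}. Jiang proved effective birationality for strongly $F$-regular weak Fano varieties whose Cartier index is fixed and prime to $p$ \cite[Theorem 1.6]{Jia25}, and boundedness results for threefolds of Fano type in large characteristic \cite{Jia26}. Our aim is to treat arbitrary $p$, with no condition on $F$-singularities or Cartier indices.

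\begin{thm}[Effective birationality]\label{thm:main}
Fix $n\ge1$ and $0<\epsilon\le1$. There are $c>0$ and $m_0$, depending only on $n$ and $\epsilon$, with the following property. Let $(X,B)$ be a projective $\Qq$-pair of dimension $n$ in characteristic $p\in\mathcal P_n$, and let $N$ be a $\Qq$-Cartier integral Weil divisor. Assume that
\begin{enumerate}
\item $(X,B)$ is $\epsilon$-lc and the non-zero coefficients of $B$ are $\ge\epsilon$,
\item $N$ is nef and big, and
\item $N-(K_X+B)$ and $N+(K_X+B)$ are pseudo-effective.
\end{enumerate}
Then the Seshadri constant of $N$ at the geometric generic point of $X$ is at least $c$, and $|mN|$ and $|K_X+mN|$ define birational maps for all $m\ge m_0$.
\end{thm}

The cases $K_X+B\equiv0$ and $(B,N)=(0,-K_X)$ give:

\begin{cor}[Calabi--Yau and Fano varieties]
Let $X$ be projective of dimension $n$ in characteristic $p\in\mathcal P_n$, and let $m\ge m_0(n,\epsilon)$.
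\begin{enumerate}
\item If $(X,B)$ satisfies condition (1) above and $K_X+B\equiv0$, then $|mN|$ is birational for every nef and big integral Weil divisor $N$.
\item If $X$ is an $\epsilon$-lc weak Fano variety, then $|-mK_X|$ is birational.
\end{enumerate}
\end{cor}

For threefolds we also obtain an analogue of \cite[Theorem 1.5]{Bir23}.

\begin{thm}[Boundedness of polarised threefolds]\label{thm:bdd}
Fix $\epsilon,v>0$ and a positive integer $r$. Consider projective $\epsilon$-lc threefold pairs $(X,B)$ in all characteristics $p>5$ such that $rB$ is integral, $K_X+B$ is nef, and
$$\vol(K_X+B+N)\le v$$
for some ample integral Weil divisor $N$. These pairs form a bounded family over $\Zz[1/30]$. In particular, $\epsilon$-lc threefolds with $K_X\equiv0$ and an ample integral Weil divisor of volume $\le v$ are bounded.
\end{thm}

\begin{rem}
For $n\ge4$, Theorem \ref{thm:main} is conditional on log resolution. The hypothesis on $N+(K_X+B)$ is not needed in characteristic $0$, and we do not remove it here. It is automatic in the corollary, and whenever $K_X+B$ is pseudo-effective.
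\end{rem}

The proof has two main ingredients. The first is Theorem \ref{thm:fib}. If $N$ is rescaled so that its Seshadri constant is about $n$, then $X$ has a rational fibration with bounded generic fibre whose base, unless it is a point, carries a divisor of very large Seshadri constant. The use of multiplicities at a general point goes back to \cite{EKL95,Nak03,HK03}; see also \cite{AI20}. Those papers differentiate sections. We use the Frobenius trace instead, in the spirit of \cite{MS14}, and we have to allow geometrically non-reduced fibres.

The second ingredient replaces weak positivity of direct images. For a fibration $Y\to T$ with generic fibre $Y_\eta$ and a divisor $D$ on $Y$, let $\rk(D)$ be the dimension of the $k(T)$-span of $H^0(Y,D)$ in $H^0(Y_\eta,D)$.

\begin{thm}[Extension from the generic fibre]\label{thm:ext}
Let $f\colon Y\to T$ be a morphism of smooth projective varieties with $f_*\Oo_Y=\Oo_T$, $\dim T=e\ge1$ and $\dim Y_\eta=d\ge1$. Let $\Delta$ be a $\Qq$-boundary with snc support, and let $\Lambda$ be an ample $\Qq$-divisor on $T$ with Seshadri constant $>e+2$ at the geometric generic point. If $D$ is a $\Qq$-divisor and $D-(K_Y+\Delta+f^*\Lambda)$ is big, then
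$$\limsup_{m}\frac{d!\,\rk(mD)}{m^d}\ \ge\ \vol(K_{Y_\eta}+\Delta_\eta),$$
where $m$ runs through the positive integers for which $mD$ is integral.
\end{thm}

In contrast with \cite{Pat14}, nothing is assumed about the singularities of the geometric generic fibre. The proof adapts the induction of Siu \cite{Siu98}, in the form given by P\u aun \cite{Pau07}.

Here is how the ingredients are combined. If the Seshadri constant of $N$ is very small, then the integrality of $N$ forces the divisors exceptional over $X$ to support a big divisor on the bounded fibre. Theorem \ref{thm:ext} excludes this. The comparison of log discrepancies with those on a bounded model follows the method of \cite{HMX14,Bir19,Bir23}.

\section{Preliminaries}

We use the terminology of \cite{KM98,Kol13}. Log discrepancies are denoted by $a(v,X,B)$, and prime divisors over $X$ are identified with their valuations. Pullbacks of $\Qq$-Cartier divisors are often denoted by the same letter. Degrees and volumes on a scheme over a field $F$ are computed over $F$. The letter $q$ denotes a power of $p$.

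\subsection{Divisors and generic points}

For Weil $\Qq$-divisors we write $D\preceq D'$ if $D'-D$ is $\Qq$-linearly equivalent to an effective divisor. For $\Qq$-Cartier divisors this relation passes to the generic fibre of a fibration, and it gives inequalities between intersection numbers with nef divisors. If $\pi\colon Y\to X$ is a birational morphism of normal projective varieties, $A$ is nef and $L$ is $\Qq$-Cartier, the negativity lemma gives
\begin{equation}\label{eq:neg}
\pi_*A\preceq L\quad\Longrightarrow\quad A\preceq\pi^*L.
\end{equation}
We also use Siu's criterion: if $A,A'$ are nef and $A^n>nA^{n-1}\cdot A'$, then $A-A'$ is big. The proof in \cite[Theorem 2.2.15]{Laz04} works in any characteristic.

After extending $k$ we assume that it is uncountable, and that the given varieties and divisors are defined over a countable algebraically closed subfield $k_0$. A point $x\in X(k)$ is \emph{generic} if it lies on no proper subvariety defined over $k_0$. The generic points form one orbit of $\operatorname{Aut}(k/k_0)$. For nef $L$, we let $\Ses(L)$ be the Seshadri constant at any of them. A relation $D\preceq D'$ between divisors defined over $k_0$ is witnessed by an effective divisor over $k_0$, which contains no generic point.

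\subsection{The Frobenius trace}

Let $\Fr$ be the $q$-th power Frobenius. For an integral divisor $M$ on a normal variety over an $F$-finite field, there is a trace map
$$\Tr\colon\Fr_*\Oo_X(K_X+qM)\to\Oo_X(K_X+M),\qquad\Tr(g^qu)=g\Tr(u).$$
We use the following standard properties.
\begin{enumerate}[(T1)]
\item At a regular point with maximal ideal $\mm$, the map $u\mapsto\Tr(su)$ is surjective if $s\notin\mm^{[q]}$.
\item At a smooth closed point of an $n$-fold over $k$, we have $\mult\Tr(u)>\frac1q\mult u-n$.
\item If $S$ is a regular divisor on a regular $X$, then the induced map $\Fr_*\omega_X(S)\to\omega_X(S)$ restricts to the trace of $S$.
\end{enumerate}
For a reduced divisor $S$ with equation $s_S$, the map $\Fr_*\omega_X(S)\to\omega_X(S)$ is $u\mapsto\Tr(s_S^{q-1}u)$. By (T1) it is surjective if $X$ is regular and $S$ is snc.

\begin{lem}\label{lem:jets}
Let $X$ be a normal projective $n$-fold, $x$ a generic point, and $L$ a nef and big $\Qq$-divisor with $\Ses(L)>n$. Let $D\sim_\Qq L+E$, where $E\ge0$ does not contain $x$, and let $D_0$ be an integral divisor. For $q\gg0$, the sheaf $\Fr_*\Oo_X(D_0+\lfloor qD\rfloor)$ is generated at $x$ by global sections.
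\end{lem}
\begin{proof}
Write $D\sim_\Qq A+E'$, where $A$ is ample, $\Ses(A)>n$, and $E'\ge0$ does not contain $x$. For a fixed sufficiently divisible $r$, write $q=ur+w$ with $0\le w<r$. Then $\lfloor qD\rfloor\sim urA+urE'+\lfloor wD\rfloor$. By Serre vanishing on the blow-up of $x$, the sections of $D_0+\lfloor qD\rfloor$ separate $nq$-jets at $x$ for $q\gg0$. Since $\mm_x^{nq}\subset\mm_x^{[q]}$, Nakayama's lemma applies.
\end{proof}

\subsection{Bounded log resolutions}

\begin{defn}\label{defn:res}
Let $Y$ be an integral projective scheme over a field and $\Xi\subsetneq Y$ a closed subset. A \emph{log resolution} of $(Y,\Xi)$ is a projective birational morphism $Z\to Y$ with $Z$ regular, together with a reduced snc divisor $\Sigma$ containing the exceptional locus and the preimage of $\Xi$. The \emph{strata} are the irreducible components of intersections of components of $\Sigma$, including $Z$ itself. They are regular, but need not be smooth. We say that $p\in\mathcal P_n$ if log resolutions exist in dimension $\le n$ over all $F$-finite fields of characteristic $p$.
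\end{defn}

The divisors $v$ with $a(v,Z,\Sigma)=0$ are the toroidal ones. Any finite set of them can be extracted by blowing up strata.

\begin{lem}\label{lem:res}
Fix $n,C,w$. Let $F_i$ be separably closed fields of characteristic $p_i\in\mathcal P_n$ with $[F_i:F_i^{p_i}]\le p_i^n$. Let $\bar Y_i\subset\Pp^C_{F_i}$ be integral of dimension $d\le n$ and degree $\le C$, with hyperplane class $H$. Let $\Xi_i\subset\bar Y_i$ be reduced of pure codimension one and degree $\le C$. After passing to a subsequence, there exist
\begin{enumerate}
\item log resolutions $(Z_i,\Sigma_i)$ of $(\bar Y_i,\Xi_i)$,
\item compositions $(Z_i',\Sigma_i')\to(Z_i,\Sigma_i)$ of blow-ups of strata, with $\Sigma_i'$ the reduced preimage of $\Sigma_i$, which extract every toroidal $v$ with $v(\Sigma_i)\le w$, and
\item very ample divisors $A_i$ on $Z_i$ and $A_i'$ on $Z_i'$ with $A_i,A_i'\preceq C'H$ for a constant $C'$,
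\end{enumerate}
such that these data, including the individual strata, are fibres of one flat projective family over an integral scheme of finite type over $\Zz$. In particular, their intersection numbers do not depend on $i$.
\end{lem}
\begin{proof}
By linear projection, $\bar Y_i$ is cut out as a set by forms of degree $\le C$, and $\Xi_i$ lies on a hypersurface of degree $\le C$ not containing $\bar Y_i$. Let $F^*$ be a non-principal ultraproduct of the $F_i$. By \cite{DS84}, the ideals of the $\bar Y_i$ are generated in bounded degree, and their ultraproduct defines an integral scheme $\bar Y^*$ over $F^*$. The field $F^*$ is separably closed. Either it has characteristic $0$, or it is $F$-finite of characteristic in $\mathcal P_n$. So we can construct (1)--(3) for $\bar Y^*$ and the ultraproduct of the hypersurface sections.

The strata are geometrically connected. Spread out all the data over a finitely generated subring $R\subset F^*$, preserving flatness, this connectedness, and the fact that $Z\setminus\Sigma\to\bar Y$ is an open immersion. For almost all $i$ there is a homomorphism $R\to F_i$ which recovers $\bar Y_i$ and the hypersurface.

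It remains to show that the strata are regular over almost all $F_i$. In characteristic $0$ they are smooth, so this is clear. In characteristic $p$ we may assume that $[F_i:F_i^p]=p^e$ for all $i$. The chosen $p$-bases of the $F_i$ and their dual derivations induce the same structure on $F^*$. A scheme $W$ of finite type and pure dimension $j$ over such a field is regular if and only if all fibres of $\Omega_{W/\mathbb F_p}$ have dimension $\le j+e$. This says that certain minors of a Jacobian matrix generate the unit ideal, where the matrix also involves the derivatives of the coefficients. Such an identity over $F^*$ holds over almost all $F_i$.
\end{proof}

\begin{lem}\label{lem:num}
Let $Z$ be a regular integral projective scheme of dimension $d$ over a separably closed field, and let $A$ be very ample.
\begin{enumerate}
\item For every $\Qq$-divisor $G\ge0$ and every divisor $v$ over $Z$, we have $v(G)\le(G\cdot A^{d-1})\,a(v,Z)$.
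\item Put $\|D\|^2=2(D\cdot A^{d-1})^2-(A^d)(D^2\cdot A^{d-2})$, omitting the second term if $d=1$. This is a Euclidean norm on numerical classes, and its inner product is integral on Cartier divisors. If $D$ is the birational pushforward of a nef divisor, then $\|D\|\le2D\cdot A^{d-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
The order of $G$ at any point is at most $G\cdot A^{d-1}$, and a divisor of order $\le1$ everywhere on a regular scheme is lc. This gives (1). Positivity in (2) is the Hodge index theorem, applied on the reduced geometric fibre, which is irreducible. The pushforward of a nef divisor is a limit of movable classes, so it satisfies $D^2\cdot A^{d-2}\ge0$.
\end{proof}

\section{Extension of sections}

\subsection{Lifting from a component of a fibre}

\begin{nota}
In this subsection, $F$ is an infinite $F$-finite field and $R=F[\tau]_{(\tau)}$. Let $\Xx$ be a regular integral scheme, flat and projective over $R$, and let $X$ be a regular irreducible component of the closed fibre. Put $K=K_\Xx+X$. Let $B_j$ be effective divisors on $\Xx$ not containing $X$ such that $\sum B_j|_X$ is reduced snc. We assume that no stratum of $(X,\sum B_j|_X)$ lies in another component of the closed fibre.

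A section on $X$ \emph{lifts} if it is the restriction of a section on $\Xx$. It is \emph{transverse} if it does not vanish identically on any stratum. Fix a very ample $H$ on $X$. A $\Qq$-divisor $G$ on $X$ is \emph{positive} if $G-(\dim X+1)H$ is ample.

Let $L$ be a divisor on $\Xx$, $G$ a positive integral divisor on $X$, and $s$ a transverse section of $L|_X-G$. We call $(L,s,G)$ \emph{liftable} if $s^mH^0(X,mG)$ lifts to $H^0(\Xx,mL)$ for all $m\gg0$.
\end{nota}

\begin{lem}\label{lem:step}
Let $B$ be a sum of distinct $B_j$. If $(L,s,G)$ is liftable and $K_X+B|_X+G$ is positive, then $(K+B+L,\ s,\ K_X+B|_X+G)$ is liftable.
\end{lem}
\begin{proof}
We first find $m_1$ and a section $\mu$ of $K+B+m_1L$ on $\Xx$ whose restriction is transverse. For one large $m$, lifts of $s^mH^0(X,mG)$ define a rational map to a projective space over $R$. At the generic point $\xi$ of a stratum this map is defined. It is quasi-finite there, because near $\xi$ the support of the closed fibre is $X$, which is embedded. Let $\Xx'$ be the normalised graph and $h\colon\Xx'\to\Xx''$ the Stein factorisation. By Zariski's main theorem, $h$ is an isomorphism over a neighbourhood of each $h(\xi)$. Pull back $\Oo(K+B)$ to $\Xx'$ and push it forward to $\Xx''$. A high twist of this sheaf is globally generated, and a general section gives $\mu$.

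Choose $m_2$ and a transverse section $w$ of $m_2G-m_1\operatorname{div}(s)$. Put $m_3=m_1+m_2$ and $c=w\mu|_X$. Then $c$ is a transverse section of $K_X+B|_X+m_3G$. For $q\gg0$, the space
$$s^qc\,H^0(X,(q-m_3)G)\ \subset\ \mu|_X\cdot s^{q-m_1}H^0(X,(q-m_1)G)$$
lifts to $K+B+qL$. Let $s_B$ be the equation of $B|_X$, and consider
$$\phi\colon\Fr_*\Oo_X((q-m_3)G)\to\Oo_X(K_X+B+G),\qquad u\mapsto\Tr(s_B^{q-1}cu).$$
Let $W$ be its image on global sections. By (T3), $sW$ lifts to $K+B+L$.

For $q\gg0$, the restriction of $c$ to each stratum has order $<q$ everywhere. Hence $s_B^{q-1}c\notin\mm^{[q]}$ at every point, and $\phi$ is surjective. Since $G$ is positive, Serre vanishing shows that the source of $\phi$, twisted by $-H$, is $0$-regular with respect to $H$ for $q\gg0$ (compare \cite{Kee08}). So $W$ contains the product of $H^0(X,H)$ with a base point free system, and is therefore very ample. Thus $\operatorname{Sym}^mW$ surjects onto $H^0(X,m(K_X+B|_X+G))$ for $m\gg0$, and the lemma follows.
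\end{proof}

\begin{prop}\label{prop:lift}
Let $\Theta=\sum\theta_jB_j$ with $\theta_j\in\Qq\cap(0,1)$, and assume that a multiple of $(K+\Theta)|_X$ has a transverse section. Let $A$ be an ample divisor on $\Xx$ with $A|_X$ positive. For every sufficiently divisible $r$, there is a base point free subspace $W_r\subset H^0(X,K+A)$ such that
$$H^0(X,r(K+\Theta))\cdot W_r$$
lifts to $H^0(\Xx,r(K+\Theta)+K+A)$.
\end{prop}
\begin{proof}
The space $H^0(X,r(K+\Theta))$ has a basis of transverse sections. Let $s$ be a member of such a basis. Choose a sufficiently ample $A'$ on $\Xx$, depending on $r$, and put
$$L_i=iK+\sum\lfloor i\theta_j\rfloor B_j+A',\qquad G_i=L_i|_X-\lfloor i/r\rfloor\operatorname{div}(s).$$
The class of $G_i$ depends only on $i$ modulo $r$, so we may assume that all $G_i$ and $L_r|_X$ are positive. The triple $(L_0,1,G_0)$ is liftable by Serre vanishing. By Lemma \ref{lem:step} and induction, $(L_i,s^{\lfloor i/r\rfloor},G_i)$ is liftable for all $i$. Indeed, when $r$ divides $i$, the additional factor $s$ only shrinks the spaces which have to lift.

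Fix $0\ne\gamma\in H^0(X,A')$. Choose $l$ larger than the order of $\gamma$ at every point, and so large that $A-A'/l$ is ample with positive restriction to $X$. For $q\gg0$ put $m=\lfloor q/l\rfloor$. The case $i=lr$ shows that $s^{lm}\gamma^m$ lifts. By Serre vanishing, so does every section on $X$ of
$$K+(q-lm)r(K+\Theta)+qA-mA'.$$
Hence $s^q\gamma^mH^0(X,K+qA-mA')$ lifts. By (T3), $sW_r$ lifts, where
$$W_r=\Tr\big(\gamma^mH^0(X,K+qA-mA')\big).$$
As $\gamma^m$ has order $<q$ everywhere, (T1) and the regularity argument above show that $W_r$ is base point free. One large $q$ works for all members of the basis.
\end{proof}

\subsection{Extension from the generic fibre}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
We may assume that $K_{Y_\eta}+\Delta_\eta$ is big. Put $F=k(T)$.

\medskip\noindent\textbf{Step 1}. In this step we modify the boundary, losing an arbitrarily small amount of volume on $Y_\eta$.

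Discard the vertical components of $\Delta$ and lower its coefficients below $1$. Blow up strata until the components of the positive part $\Delta'$ of the log pullback are disjoint; this is the combinatorial argument of \cite[Proposition 2.36]{KM98}. Call the new variety $Y'$. Let $G$ be a general member of $|m(K_{Y'_\eta}+\Delta'_\eta)|$ divided by $m$, for $m$ large and divisible. Let $\Theta'$ be the closure of $\Delta'_\eta-\Delta'_\eta\wedge G$.

Subtracting at most the asymptotic fixed multiplicities does not change the volume. So, by continuity, $\vol(K_{Y'_\eta}+\Theta'_\eta)$ is as close as we wish to $\vol(K_{Y_\eta}+\Delta_\eta)$. The member $G-\Delta'_\eta\wedge G$ of $|K_{Y'_\eta}+\Theta'_\eta|_\Qq$ contains no stratum of $\Theta'_\eta$.

It now suffices to find a divisor $A_1$ on $Y'$ such that
\begin{equation}\label{eq:rk}
\rk\big(r(K_{Y'}+\Theta'+\Lambda)+A_1\big)\ge h^0\big(r(K_{Y'_\eta}+\Theta'_\eta)\big)
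\end{equation}
for all sufficiently divisible $r$. Indeed, the pushforward of $\Theta'$ is $\le\Delta$, so the left side is at most $\rk(rD)$ for large $r$.

\medskip\noindent\textbf{Step 2}. In this step we prove \eqref{eq:rk} by deformation to the normal cone.

Let $z\in T(F)$ be the tautological point and $R=F[\tau]_{(\tau)}$. Let $\mathcal T$ be the blow-up of $T_R$ at the point $z$ of the closed fibre, with exceptional divisor $P\cong\Pp^e_F$. The divisor $\Lambda-(e+2)P$ is ample on both components of the closed fibre, hence ample. Let $\Gamma$ be a general member of $|b(\Lambda-(e+2)P)|$ for large divisible $b$. Then $\Gamma\cap P$ is smooth, and none of its components lies in the other component of the closed fibre.

The morphism $Y'_F\to T_F$ is flat over a neighbourhood of $z$, with fibre $Y'_\eta$ over $z$. So $\Xx=Y'_R\times_{T_R}\mathcal T$ is the blow-up of $Y'_R$ along a regular subscheme. It is regular, with exceptional divisor $X=Y'_\eta\times\Pp^e$. Let $\Theta$ be the sum of the pullbacks of $\Theta'$ and $\frac1b\Gamma$. Then
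$$(K_\Xx+X+\Theta)|_X\sim_\Qq(K_{Y'_\eta}+\Theta'_\eta)\boxtimes\Oo(1),$$
and Proposition \ref{prop:lift} applies. We take $A$ to be a pullback from $Y'$ minus a multiple of $X$. On the generic fibre of $\Xx\to\operatorname{Spec}R$, the divisor $K_\Xx+X+A$ then comes from a divisor $A_1$ on $Y'$.

The strict transform of $z\times\operatorname{Spec}R$ meets $P$ in a point $o$, and its preimage in $\Xx$ is $Y'_\eta\times\operatorname{Spec}R$. Since $W_r$ is base point free, we obtain $h^0(r(K_{Y'_\eta}+\Theta'_\eta))$ sections on $\Xx$ which are linearly independent on $Y'_\eta\times o$. By flatness they are independent on $Y'_\eta\otimes_FF(\tau)$. This proves \eqref{eq:rk}.
\end{proof}

\section{Fibrations with bounded fibres}

\subsection{Adjoint linear systems}

\begin{lem}\label{lem:adj}
Let $X$ be a normal projective $n$-fold and $L$ a nef and big $\Qq$-divisor with $\Ses(L)>n$. Let $M_0\succeq3L$ be an integral divisor and put $M=K_X+M_0$.
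\begin{enumerate}
\item $|M|$ defines a birational map and $h^0(M)\ge L^n/n!$.
\item Let $V$ be a subvariety through a generic point $x$. Let $0\le G\sim_\Qq tL$ with $t\le1$ and $\mult_VG<1$. Then some section of $M$ does not vanish on $V$ and has multiplicity $>\mult_xG-n$ at $x$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\mathcal K=k(X)$, $q\gg0$ and $U=H^0(\lfloor qL\rfloor)\subset\mathcal K$. By Lemma \ref{lem:jets}, $U$ spans $\mathcal K$ over $\mathcal K^q$. For the same reason, there are sections $b_1,\dots,b_{q^n}$ of $K_X+qM_0-2\lfloor qL\rfloor$ which form a basis of the generic stalk over $\mathcal K^q$. The map
$$\psi(u)=(\Tr(ub_j))_j$$
is injective on $\mathcal K$, satisfies $\psi(g^qu)=g\psi(u)$, and sends $U\cdot U$ into $H^0(M)^{\oplus q^n}$. Hence $\dim U\le q^nh^0(M)$, which gives the inequality.

Let $\mathcal K_1$ be the field generated by the ratios of sections of $M$. Using $\psi$, we see that the $\mathcal K_1^q$-span of $U\cdot U$ has dimension $\le q^n$. The $\mathcal K_1^q$-span $U_1$ of $U$ has dimension $\ge q^n$. So $uU_1$ is the span of $U\cdot U$ for every non-zero $u\in U$. Thus $U_1$ is stable under the ratios of elements of $U$, which generate $\mathcal K$. Therefore $U_1=\mathcal K$ and $[\mathcal K:\mathcal K_1^q]=q^n$, that is, $\mathcal K_1=\mathcal K$.

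(2) Let $s$ be the equation of $\lceil qG\rceil$. For $q\gg0$ it has order $<q$ along $V$. By Lemma \ref{lem:jets}, $\Fr_*\Oo_X(K_X+qM_0-\lceil qG\rceil)$ is generated by global sections at $x$, hence at the generic point of $V$. By (T1), there is a global section $u$ such that $\Tr(su)$ does not vanish on $V$. Now apply (T2).
\end{proof}

\begin{nota}\label{nota:L}
For the rest of this section, $X$ is a normal projective $n$-fold in characteristic $p\in\mathcal P_n$, $L$ is a nef and big $\Qq$-divisor, and $M_0$ is an integral divisor, with
$$\Ses(L)>n,\qquad K_X\preceq2L,\qquad3L\preceq M_0\preceq4L.$$
Thus $M=K_X+M_0\preceq6L$. Let $\bar X\subset\Pp^h$ be the image of $X$ under $|M|$, and let $H$ be the hyperplane class, pulled back to any model dominating $X$ and $\bar X$.
\end{nota}

We have $H^n\ge h+1-n$, so $H^n\ge(h+1)/(n+1)$. By \eqref{eq:neg}, Lemma \ref{lem:adj}(1) and Siu's criterion, there is a constant $C_n$ such that
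\begin{equation}\label{eq:HL}
H\preceq6L,\qquad L\preceq C_nH,\qquad\deg\bar X\le C_n(h+1).
\end{equation}

For a generic point $x$ and a positive integer $t$, let $\Bs_t(x)$ be the intersection of the supports of all $G\in|L|_\Qq$ with $\mult_xG\ge t$. If there is no such $G$, then $\Bs_t(x)=X$.

\begin{lem}\label{lem:mult}
Let $V\subset\Bs_t(x)$ be a subvariety through $x$. If $G\in|L|_\Qq$ and $\mult_xG\ge(n+6)t^2$, then $\mult_VG\ge t$.
\end{lem}
\begin{proof}
Otherwise, Lemma \ref{lem:adj}(2) applied to $G/t$ gives a member of $|M|$ which has multiplicity $\ge6t$ at $x$ and does not contain $V$. Add a member of $|6L-M|_\Qq$ defined over $k_0$ and divide by $6$. The result contradicts $V\subset\Bs_t(x)$.
\end{proof}

\begin{lem}\label{lem:eq}
There is an integer $j$, depending only on $n$, such that $\bar X$ is an irreducible component of the common zero set of the forms of degree $j$ which vanish on it.
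\end{lem}
\begin{proof}
If this fails for $j$, then the zero set contains an $(n+1)$-dimensional variety $X'\supset\bar X$, and $h>n$. The Hilbert functions of $X'$ and $\bar X$ agree in degree $j$, so their value is at most $j^n\deg\bar X+n$.

Take a general finite projection $X'\to\Pp^{n+1}$. A general fibre is a linear section which spans a $\Pp^{h-n-1}$. So there are $h-n$ linear forms on $X'$ which are independent over the coordinate ring of $\Pp^{n+1}$. By \eqref{eq:HL},
$$(h-n)\binom{j+n}{n+1}\le C_n(h+1)j^n+n.$$
Since $(h+1)/(h-n)\le n+2$, this bounds $j$.
\end{proof}

\subsection{Construction of the fibration}

When we work with a sequence, we suppress its index $i$. The letter $C$ denotes constants independent of $i$, which may change from line to line.

\begin{thm}\label{thm:fib}
Consider a sequence of triples $(X,L,M_0)$ as in Notation \ref{nota:L}, with $\Ses(L)<n+1$. After passing to a subsequence, there are an integer $1\le d\le n$, resolutions $Y\to X$ dominating $\bar X$, morphisms $f\colon Y\to T$ onto smooth projective varieties of dimension $n-d$ with $f_*\Oo_Y=\Oo_T$, and base point free divisors $\Lambda$ on $T$, such that:
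\begin{enumerate}
\item the image of $Y_\eta$ in $\Pp^h_{k(T)}$ has degree $\le C$ and spans a linear space of dimension $\le C$;
\item $f^*\Lambda\preceq CL$;
\item if $d<n$, then $\Ses(\Lambda)\to\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
\noindent\textbf{Step 1}. In this step we find the fibre through a generic point $x$.

Let $d_i(t)=\dim_x\Bs_t(x)$. It is non-decreasing in $t$. Since $\Ses(L)<n+1$, some curve $\Gamma\ni x$ satisfies $L\cdot\Gamma<(n+1)\mult_x\Gamma$, and hence $d_i(n+1)\ge1$. By a diagonal argument, we may assume that there are $d\ge1$, $t_0$, and integers $\kappa=\kappa_i\to\infty$ with
$$d_i(t_0)=d_i((n+6)\kappa^2)=d,\qquad\kappa\ge6t_0+n.$$
If $d=n$, counting sections gives $L^n\le t_0^n$. Then we take $T$ to be a point and $\Lambda=0$. So assume that $d<n$.

Let $V$ be a $d$-dimensional component of $\Bs_\kappa(x)$ through $x$. It is also a component of $\Bs_{(n+6)\kappa^2}(x)$. A very general $y\in V$ is a generic point of $X$, and Lemma \ref{lem:mult} gives
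$$\Bs_\kappa(y)\subset\Bs_{(n+6)\kappa^2}(x).$$
Near $y$, the right side is $V$ and the left side has dimension $d$. So $V$ is the only component of $\Bs_\kappa(y)$ through $y$. As generic points are conjugate, $V$ is also the only component of $\Bs_\kappa(x)$ through $x$. In particular $V\subset\Bs_{t_0}(x)$, and
\begin{equation}\label{eq:hor}
L\cdot\Gamma\ge\kappa\mult_x\Gamma\quad\text{for every curve }\Gamma\ni x\text{ not contained in }V.
\end{equation}

Let $\bar V\subset\bar X$ be the image of $V$, and let $F'$ be generated over $k_0$ by the ratios of its Chow coordinates. Since $\bar V$ is reduced, it is defined over $F'$. Put $K_0=k_0(x)\cong k_0(X)$. By the uniqueness of $V$, the elements of $F'$ are purely inseparable over $K_0$, and likewise over $k_0(y)$. As $y$ is generic on $V$ over $F'$, we get $\operatorname{trdeg}_{k_0}F'=n-d$. It follows that $x$ is also generic on $V$ over $F'$.

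Let $F_0\subset K_0$ consist of the elements algebraic over $F'$. It is algebraically closed in $K_0$ and has transcendence degree $n-d$. It defines a rational fibration whose reduced fibre through $x$ is $V$. Choose a smooth projective model $T$ of $F_0$ over which the closure $\mathcal U\subset T\times\Pp^h$ of the image of $X$ is flat. Let $Y$ be a sufficiently high resolution of $X$, defined over $k_0$ and dominating $\mathcal U$.

\medskip\noindent\textbf{Step 2}. In this step we prove (1).

Let $\Pi\subset\Pp^h$ be cut out by the sections of $M$ with multiplicity $\ge6t_0$ at $x$. It is defined over $K_0$ and has dimension $\rho-1$, where $\rho\le\binom{6t_0-1+n}{n}$. Since $M\preceq6L$ and $V\subset\Bs_{t_0}(x)$, we have $\bar V\subset\Pi$. A subvariety through $x$ which is not contained in $V$ is not contained in $\Bs_{6t_0+n}(x)$. By Lemma \ref{lem:adj}(2), its image is not contained in $\Pi$. So $\bar X\cap\Pi=\bar V$ as sets near the image of $x$.

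By Lemma \ref{lem:eq} and the genericity of $x$, the variety $\bar V$ is a component of a subset of $\Pi$ defined over $K_0$ by forms of degree $j$. Let $W$ be the integral $K_0$-scheme whose geometric support is $\bar V$, and let $q_0$ be its geometric multiplicity, which is a power of $p$. B\'ezout's theorem over $K_0$ gives
$$q_0\deg\bar V=\deg W\le j^\rho.$$
The Chow form of $W$ is the $q_0$-th power of that of $\bar V$. Hence $F'\subset F'':=F_0^{1/q_0}$, and $[F'':F_0]=q_0^{n-d}$ is bounded. The generic fibre of $\mathcal U$ over $F_0$ is the image of $\bar V_{F''}\to\Pp^h_{F_0}$. So it has degree $\le q_0^{n-d}\deg\bar V$, and the linear forms on it span a space of dimension $\le q_0^{n-d}\rho$. This gives (1).

\medskip\noindent\textbf{Step 3}. In this step we define $\Lambda$ and prove (2).

Let $\xi$ be the hyperplane class of $\Pp^h$, and let $\Lambda$ be the pushforward of $\xi^{d+1}\cdot[\mathcal U]$ to $T$. It is base point free, because $d+1$ general hyperplanes have no common point on a given fibre.

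Consider the image of the jet map from $H^0(M)\otimes\Oo$ to the sheaf of principal parts of $\Oo(H)$ of order $6t_0-1$, on a resolution $Y_1$ dominating $\bar X$. It has rank $\rho$. Its graded pieces are subsheaves of $\operatorname{Sym}^l\Omega_{Y_1}\otimes\Oo(H)$ with $l<6t_0$. The sheaf $\Omega^{n-1}_{Y_1}(nH)$ is generically generated, so $\Omega_{Y_1}$ embeds into $\Oo(K_{Y_1}+nH)^{\oplus n}$. Hence the determinant of the image is $\preceq\rho H+b(K_{Y_1}+nH)$ for a bounded $b\ge0$.

We may assume that $Y$ dominates $Y_1$ and resolves the induced map to the Grassmannian. Let $\mathcal J$ be the resulting rank $\rho$ quotient bundle of $H^0(M)\otimes\Oo_Y$. Its determinant is nef, and is a moving part of the determinant just considered. By $K_X\preceq2L$ and \eqref{eq:neg},
$$\det\mathcal J\preceq CL.$$

The fibre of $\Pp(\mathcal J)\subset Y\times\Pp^h$ over $x$ is $\Pi$. Let $\mathcal V=(Y\times_T\mathcal U)_{\rm red}$. It is irreducible, and its multiplicity in $Y\times_T\mathcal U$ is bounded by (1). By Step 2, $\mathcal V$ is a component of the base locus of a subsystem of $|j\xi|$ on $\Pp(\mathcal J)$. It has codimension $\rho-1-d$. Intersect with members of this subsystem one at a time, each time keeping a component which contains $\mathcal V$. As $\xi$ is base point free, we find that $(j\xi)^{\rho-1-d}-[\mathcal V]$ is rationally equivalent to an effective cycle. Now multiply by $\xi^{d+1}$ and push forward to $Y$. The pushforward of $\xi^\rho$ is $\det\mathcal J$, and by flatness the pushforward of $\xi^{d+1}\cdot[Y\times_T\mathcal U]$ is $f^*\Lambda$. So $f^*\Lambda\preceq C\det\mathcal J$, and (2) follows.

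\medskip\noindent\textbf{Step 4}. In this step we prove (3).

Let $\Gamma\subset T$ be a curve through $z=f(x)$. We identify $\mathcal U$ with $X$ near $x$. Cut $\mathcal U$ by $d$ general hyperplanes through the image of $x$. The result $T_1$ is smooth at $x$, and $T_1\to T$ is quasi-finite there, hence flat. Let $\ell$ be the length of its fibre at $x$, and put $\Gamma_1=T_1\times_T\Gamma$.

By flatness, the Samuel multiplicity of $\mm_z\Oo_{\Gamma_1,x}$ is $\ell\mult_z\Gamma$. Since $\mm_x^\ell\subset\mm_z\Oo_{\Gamma_1,x}$, we get $\mult_x\Gamma_1\ge\mult_z\Gamma$. The components of $\Gamma_1$ through $x$ dominate $\Gamma$, so they do not lie in $V$. By \eqref{eq:HL} and \eqref{eq:hor},
$$\Lambda\cdot\Gamma=\xi^{d+1}\cdot[\mathcal U\times_T\Gamma]\ge\frac{\kappa}{C_n}\mult_x\Gamma_1\ge\frac{\kappa}{C_n}\mult_z\Gamma.$$
Thus $\Ses(\Lambda)\ge\kappa/C_n$.
\end{proof}

\subsection{Degree of the boundary}

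\begin{lem}\label{lem:deg}
Assume that we are in the situation of Theorem \ref{thm:fib}, or in that of Notation \ref{nota:L} with $L^n$ bounded, $T$ a point and $\Lambda=0$. Let $\pi\colon Y\to X$ be the resolution, and let $S$ be a reduced snc divisor on $Y$ with $\pi_*S\preceq CL$. Then $S\cdot H^{d-1}\cdot Y_\eta$ is bounded.
\end{lem}
\begin{proof}
Let $H'=H+f^*\Lambda$, and let $g\colon Y\to Y'$ be the birational contraction which it defines. The trace map
$$\Fr_*g_*\Oo_Y(K_Y+S+q(n+1)H')\to g_*\Oo_Y(K_Y+S+(n+1)H')$$
is surjective where $g$ is an isomorphism. For $q\gg0$ its source is $0$-regular, hence globally generated. Resolve the system $|K_Y+S+(n+1)H'|$ and let $A$ be its moving part. Every fixed divisor $E$ is exceptional over $Y'$. So $E\cdot H'^{n-1}=0$, and since $\Lambda^{n-d}>0$ we get $E\cdot H^{d-1}\cdot Y_\eta=0$.

We have $A\preceq CL\preceq CH$ by \eqref{eq:neg} and \eqref{eq:HL}. Also $K_Y+(n+1)H\succeq0$, since $\Omega^n_{\Pp^h}(n+1)$ is globally generated. Therefore
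$$S\cdot H^{d-1}\cdot Y_\eta\le A\cdot H^{d-1}\cdot Y_\eta\le C\,H^d\cdot Y_\eta\le C.\qedhere$$
\end{proof}

\section{Effective birationality}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The divisor $2N-(K_X+B)$ is big, so $K_X\preceq K_X+B\preceq2N$. It is enough to bound $\Ses(N)$ from below. Indeed, suppose that $\Ses(\lambda N)>n$ and $m\ge3\lambda+2$. Then both $mN$ and $mN-K_X$ are $\succeq3\lambda N$, and Lemma \ref{lem:adj}(1) applies.

Suppose that there is a sequence of triples $(X,B,N)$ with $\Ses(N)\to0$. Choose rational numbers $\lambda\to\infty$ such that $L=\lambda N$ satisfies $n<\Ses(L)<n+1$. With $M_0=\lceil3\lambda\rceil N$ we are in the situation of Theorem \ref{thm:fib}. We take $f\colon Y\to T$, $\Lambda$ and $d$ from that theorem, and we may assume that $Y$ is a log resolution of $(X,B)$. Let $B_Y$ be the strict transform of $B$ plus the reduced exceptional divisor, and put $S=\lceil B_Y\rceil$.

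\medskip\noindent\textbf{Step 1}. In this step we construct bounded models of the generic fibre.

Since $K_X+M_0\succeq0$, we have $-K_X\preceq4L$. Hence $\epsilon\lceil B\rceil\le B\preceq6L$. By Lemma \ref{lem:deg}, $S\cdot H^{d-1}\cdot Y_\eta$ is bounded.

Base change $Y_\eta$ to the separable closure of $k(T)$. It remains regular and integral, and degrees, volumes and log discrepancies do not change. A divisor $v$ over $Y_\eta$ lies above a divisor over $X$, so it makes sense to write $a(v,X,B)$ and to say that $v$ is exceptional over $X$.

Apply Lemma \ref{lem:res}, with $w=2/\epsilon$, to the image of $Y_\eta$ in projective space and the divisorial part of the image of $S_\eta$. We obtain $(Z,\Sigma,A)$ and $(Z',\Sigma',A')$. A prime divisor on $Z$ outside $\Sigma$ is a divisor on $Y_\eta$ outside $S_\eta$, and the same holds for $Z'$. By \eqref{eq:HL} and $A,A'\preceq CH$, the pushforwards of $N$ from a common model satisfy
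\begin{equation}\label{eq:small}
N_Z\cdot A^{d-1}\le C/\lambda,\qquad N_{Z'}\cdot A'^{d-1}\le C/\lambda.
\end{equation}

\medskip\noindent\textbf{Step 2}. In this step we show that, for $i\gg0$,
\begin{equation}\label{eq:disc}
a(v,X,B)\ge\tfrac\epsilon2\,a(v,Z)\quad\text{for every divisor }v\text{ over }Z,
\end{equation}
and that every divisor exceptional over $Z'$ is exceptional over $X$.

Let $U$ be a normal projective model which contains $v$ and dominates $Y_\eta$ and $Z'$, with $g\colon U\to Z$. Write $K_U+\Delta_U$ for the pullback of $K_X+B$, and put $\Delta_Z=g_*\Delta_U$. By Step 1, $\Delta_Z\le(1-\epsilon)\Sigma$. Thus
\begin{equation}\label{eq:snc}
a(v,Z,\Delta_Z)\ge a(v,Z,\Sigma)+\epsilon\,v(\Sigma)\ge\epsilon\,a(v,Z).
\end{equation}
For a $\Qq$-divisor $D$ on $U$, let $\delta(D)$ be the coefficient of $v$ in $g^*g_*D-D$. It is linear in $D$ and depends only on the $\Qq$-linear equivalence class. We have
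$$a(v,X,B)-a(v,Z,\Delta_Z)=\delta(K_U+\Delta_U).$$
Choose $0\le G\sim_\Qq2N-(K_X+B)$, pull it back to $U$, and put $G_Z=g_*G$. Since $3N-G$ is pseudo-effective, \eqref{eq:small} gives $G_Z\cdot A^{d-1}\le C/\lambda$. By Lemma \ref{lem:num}(1),
$$\delta(G)\le v(G_Z)\le\frac C\lambda\,a(v,Z).$$
The negativity lemma gives $\delta(N)\ge0$. Therefore
\begin{equation}\label{eq:comp}
a(v,X,B)\ge a(v,Z,\Delta_Z)-\frac C\lambda\,a(v,Z).
\end{equation}
Together with \eqref{eq:snc}, this proves \eqref{eq:disc}.

Now suppose that $v$ is exceptional over $Z$ but not over $X$. Then $a(v,X,B)\le1$, so $a(v,Z)\le2/\epsilon$. By \eqref{eq:comp}, $a(v,Z,\Delta_Z)<1+\epsilon$ for $i\gg0$, uniformly in $v$. Assume that the integer $a(v,Z,\Sigma)$ is positive. Then either $v(\Sigma)\ge1$, or $a(v,Z,\Sigma)=a(v,Z)\ge2$. Both contradict \eqref{eq:snc}. So $v$ is toroidal and $v(\Sigma)=a(v,Z)\le w$. Hence $v$ is a divisor on $Z'$.

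\medskip\noindent\textbf{Step 3}. Let $E_1,\dots,E_s$ be the prime divisors on $Z'$ which are exceptional over $X$, and put $E=\sum E_j$. In this step we bound $\vol(E)$ from below.

The $E_j$ are components of $\Sigma'$. Since $N$ is integral on $X$, we can write
$$N_{Z'}=I-\sum\alpha_jE_j,\qquad I\text{ integral},\quad0\le\alpha_j<1.$$
Consider the norm of Lemma \ref{lem:num}(2) for $A'$. The numbers $s$ and $\|E_j\|$ are bounded, and $\|N_{Z'}\|\le C/\lambda$ by \eqref{eq:small}. So the Gram matrix of $I,E_1,\dots,E_s$ has bounded integer entries. Passing to a subsequence, we may assume that it is constant.

The distance from $I$ to the span of the $E_j$ is then constant and at most $C/\lambda$, so it is zero. Thus $L_{Z'}=\lambda N_{Z'}$ lies in that span. Its norm is bounded and the Gram matrix is fixed, so
$$L_{Z'}\equiv\sum c_jE_j\quad\text{with }|c_j|\le C.$$
As $H\preceq6L$, we get $C^d\vol(E)\ge\vol(L_{Z'})\ge6^{-d}$.

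\medskip\noindent\textbf{Step 4}. In this step we reach a contradiction.

Write $K_Y+B_Y=(K_X+B)+Q$, where $Q=\sum a(v,X,B)\,v$ and the sum runs over the exceptional divisors of $Y\to X$. Let $v$ be a divisor on $Y_\eta$ with $v(E)>0$. It is one of the $E_j$ or is exceptional over $Z'$. In both cases it is exceptional over $X$, by Step 2. Moreover,
$$v(E)\le v(\Sigma)\le a(v,Z)\le\tfrac2\epsilon\,a(v,X,B).$$
Hence $\vol(Q_\eta)\ge(\epsilon/2)^d\vol(E)$.

Choose an ample $\Qq$-divisor $A_Y\preceq N$ on $Y$. By Bertini's theorem there is a boundary $\Delta\sim_\Qq B_Y+N+A_Y$ with snc support. As $K_X+B+N$ is pseudo-effective, Step 3 gives a constant $c_1>0$ with
\begin{equation}\label{eq:low}
\vol(K_{Y_\eta}+\Delta_\eta)\ge\vol(Q_\eta)\ge c_1.
\end{equation}
On the other hand, $K_Y+\Delta\preceq4N+Q$, and $Q$ is effective and exceptional over $X$. If $d=n$, this gives $c_1\le(4/\lambda)^nL^n\to0$, which is absurd.

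Assume that $d<n$. Since $\Ses(\Lambda)\to\infty$ and $f^*\Lambda\preceq CL$, we can rescale $\Lambda$ and add a small ample divisor to obtain an ample $\Qq$-divisor $\Lambda'$ with
$$\Ses(\Lambda')>\dim T+2,\qquad f^*\Lambda'\preceq\beta L,\qquad\beta\to0.$$
Put $\beta'=\beta+5/\lambda$. Theorem \ref{thm:ext} applies to $D=\beta'L+Q$. Since $Q$ is exceptional, for sufficiently divisible $m$ we have
$$\rk(mD)=\rk(m\beta'L)\le h^0(Y_\eta,m\beta'L).$$
By \eqref{eq:low} and \eqref{eq:HL}, $c_1\le\beta'^d\,L^d\cdot Y_\eta\le C\beta'^d\to0$. This contradiction completes the proof.
\end{proof}

\section{Boundedness of polarised threefolds}

We use the following fact. A projective klt threefold pair with big log canonical divisor has a canonical model over any algebraically closed field of characteristic $0$ \cite{BCHM10} or $p>5$ \cite{Bir16}.

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
We may assume that $\epsilon$ is rational and $\epsilon\le1/r$. It suffices to show that every sequence of such pairs has a subsequence on which $X$ and $B$ have bounded degree in some projective embedding.

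\medskip\noindent\textbf{Step 1}. In this step we realise $X$ as the canonical model of a bounded snc pair.

The divisor $N'=N+r(K_X+B)$ is ample and integral, has volume $\le r^3v$, and satisfies the hypotheses of Theorem \ref{thm:main}. Choose $G\in|m_0N'|$ and a fixed integer $\lambda$ with $\Ses(\lambda N')>3$. With $L=\lambda N'$ and $M_0=3L$ we are in the situation of Notation \ref{nota:L}, and $L^3$ is bounded.

On a log resolution of $(X,B+G)$ dominating $\bar X$, let $S$ be the reduced divisor supported on the exceptional divisors and the strict transform of $B+G$. By Lemma \ref{lem:deg}, $S\cdot H^2$ is bounded. Lemma \ref{lem:res}, with $w=1/\epsilon$, gives bounded models $(Z,\Sigma,A)$ and $(Z',\Sigma',A')$.

We argue as in Step 2 of the previous proof. Since $K_X+B$ and $G$ are nef, the negativity lemma, \eqref{eq:snc} and Lemma \ref{lem:num}(1) give
$$a(u,X,B)\ge a(u,Z,\Delta_Z)\ge\epsilon\,a(u,Z),\qquad u(G)\le u(G_Z)\le C\,a(u,Z)$$
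for every divisor $u$ over $X$. Hence $(X,B+tG)$ is $\frac\epsilon2$-lc for a fixed rational $t>0$. As before, the first inequality and \eqref{eq:snc} show that every prime divisor on $X$ is a divisor on $Z'$.

Let $\Gamma$ be the strict transform of $B+tG$ on $Z'$, plus $(1-\frac\epsilon2)$ times the sum of the divisors exceptional over $X$. Then $(Z',\Gamma)$ is klt, and its canonical model is $(X,B+tG)$. The divisor $\Gamma$ is supported on $\Sigma'$ and its coefficients lie in a finite set. Passing to a subsequence, we may assume that they do not depend on $i$. By Theorem \ref{thm:main}, applied to a fixed integral multiple of $K_X+B+tG$, there is a fixed $m$ such that $|m(K_{Z'}+\Gamma)|$ is birational.

\medskip\noindent\textbf{Step 2}. In this step we construct the canonical models in a family.

The pairs $(Z'_i,\Gamma_i)$ are geometric fibres of one family, over points $\tau_i$ of a scheme of finite type over $\Zz$. Replace the base by a minimal closed subset containing $\tau_i$ for infinitely many $i$, with its reduced structure. It is integral, and each of its non-empty open subsets contains $\tau_i$ for infinitely many $i$. Its generic point has characteristic $0$ or $>5$. The geometric generic fibre is an snc klt pair. By generic base change for $|m(K_{Z'}+\Gamma)|$, its log canonical divisor is big. So it has a canonical model.

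Spread out this model, a common resolution, and the effective exceptional difference of the two log pullbacks, over a generically finite cover of an open subset of the base. After shrinking, the geometric fibres of the spread-out model are normal and are the canonical models of the corresponding pairs. Hence infinitely many of the pairs $(X_i,B_i+tG_i)$ are fibres of one projective family. In particular, $X_i$ and $B_i$ have bounded degree along this subsequence.
\end{proof}

\end{document}
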